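# The scaling limit of the O(n) gasket for n = 2cos(π/m)

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical loop $O(n)$ model on the honeycomb lattice is conjectured to converge to a conformal loop ensemble. We prove this for $n=2\cos(\pi/m)$, $m\ge4$, and for $n=2$: the collection of all loops converges to the nested $\mathrm{CLE}_\kappa$ with $\kappa=4m/(m+1)$. We deduce that the lattice gasket, the set of sites surrounded by no loop, has expectation dimension $2-(m^2-4)/(8m(m+1))$, as predicted by Duplantier and Saleur. For $n=\sqrt2$ this gives the magnetic exponent $3/40$ of the tricritical Ising universality class.

## 1. Introduction

The conformal loop ensembles $\mathrm{CLE}_\kappa$ were introduced as candidate scaling limits of the loop $O(n)$ model [Sh, SW]. This model is a random family of disjoint loops on the honeycomb lattice, with weight $x$ per edge and $n$ per loop. Nienhuis [N] predicted that it is critical at $x_c(n)=(2+\sqrt{2-n})^{-1/2}$. Its loops should then converge to $\mathrm{CLE}_\kappa$, where $n=-2\cos(4\pi/\kappa)$ and $\kappa\le4$ [KN, Sh].

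We regard the honeycomb lattice as the dual of $\mathbb T=\mathbb Z+e^{i\pi/3}\mathbb Z$, so loops pass through triangles and go around sites. The *gasket* is the set of sites that no loop surrounds. Throughout, $m\in\{4,5,\dots\}\cup\{\infty\}$ and
$$n=2\cos\frac\pi m,\qquad x=x_c(n),\qquad \kappa=\frac{4m}{m+1},\qquad \sigma=\frac{m+3}{4m}\in\Big[\frac14,\frac12\Big).$$
Two loop collections are $\eta$-close if there is a partial matching between them which covers all loops of diameter above $\eta$, and in which matched loops are within uniform distance $\eta$ up to reparametrization. Our main results are the following.

**Theorem 1.1.** *Let $D$ be a Jordan domain. Let $\Omega_\delta$ be simply connected unions of triangles of $\delta\mathbb T$ which, as $\delta\to0$, eventually contain each compact subset of $D$ and lie in each neighborhood of $\overline D$. Then the loops of the $O(n)$ model in $\Omega_\delta$ converge in law to the nested $\mathrm{CLE}_\kappa$ in $D$.*

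**Theorem 1.2.** *In the lattice hexagon of radius $L$, the center belongs to the gasket with probability $L^{-\alpha+o(1)}$, and the expected size of the gasket is $L^{2-\alpha+o(1)}$, where*
$$\alpha=\frac{(8-\kappa)(3\kappa-8)}{32\kappa}=\frac{m^2-4}{8m(m+1)}.\tag{1.1}$$

For $n=\sqrt2$, give the sites heights in $\{-1,0,1\}$ which equal $1$ on the boundary and change by one across each loop, using fair coins for the choices. This is the dilute $A_3$ model, a lattice version of the tricritical Ising model. The mean height of a site is its probability of lying in the gasket, which is $L^{-3/40+o(1)}$ at the center.

The exponent (1.1) comes from the Coulomb gas calculations of Duplantier and Saleur [DS, Du]. In the continuum, $2-\alpha$ was shown to be the dimension of the CLE gasket by Schramm, Sheffield and Wilson [SSW], Nacu and Werner [NW], and Miller, Sun and Wilson [MSW]. Convergence to CLE is known for percolation [CN] and Ising spins [BH]. Recent preprints treat the square-lattice random-cluster model with $1\le q\le4$, where $4\le\kappa\le6$ [O1, A2], and the height function of the $O(2)$ model [O2]. For the honeycomb model with $1<n<2$, Duminil-Copin, Glazman, Peled and Spinka [DGPS] proved positive association and crossing estimates. We know of no earlier proof of either theorem in this range.

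Simple CLE loops touch neither each other nor the boundary, so they cannot be found by iterating chordal interfaces, as in percolation. The Ising proof uses an auxiliary random-cluster model for this purpose. We instead adapt to the lattice the bubble exploration of Sheffield and Werner [SW]. A step of size $\varepsilon$ costs capacity of order $\varepsilon^2$, and we show that it finds a macroscopic loop with probability of order $\varepsilon^{8/\kappa-1}\gg\varepsilon^2$. The unknown lattice constants therefore affect only the speed of the exploration.

This argument works for every $n\in[1,2]$, given the limit of a single chord in arbitrarily rough domains. We obtain that input from Smirnov's observable [Sm] by reflection positivity, which is the only reason for our restriction on $n$. Other values of $n$, and the dense phase, are not treated. Two ideas in this part come from elsewhere. The description of the observable by a strand passing over the loops appears in [F]; see also [IWWZ]. Reflection positivity was used for height functions in [DKLM, O2, A1], and [A1] uses it to transfer information from the plane to domains.

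### Outline

Section 2 collects the estimates we need on the lattice model and on SLE bubbles. Section 3 proves Theorems 1.1 and 1.2.

## 2. Preliminaries

Constants, including those implicit in $\lesssim$ and $\asymp$, may depend on $m$ and on the shape of a figure, but not on its size. Lengths are rounded to the lattice. We write $H_r$ for the lattice hexagon of radius $r$ about the origin.

### 2.1. Loops with two ends

A *discrete domain* is a disc assembled from finitely many triangles of $\mathbb T$, six around each interior site. It may overlap itself, and we call it *planar* if it does not.

In a configuration, each triangle is empty or holds an arc joining two of its edge midpoints through its center. Arcs continue across all midpoints, except for zero or two midpoints called *ends*. Thus there are loops, and possibly one path $\gamma$. The weight is $w=x^{\#\text{arcs}}n^{\#\text{loops}}$, and $Z(\cdot)$ is the total weight under the listed conditions. Boundary midpoints are vacant unless they are ends. When both ends are on the boundary, $\gamma$ is called the *chord*.

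A *wall* is a path in $\mathbb T$ with vacant midpoints. A *boundary condition* on a lattice polygon lists its occupied boundary midpoints and pairs them by disjoint curves on the other side. At most one is left unpaired, and it is then an end. A *box* is a polygon deleted from the lattice and given a boundary condition.

Switching occupation along a path of bounded length changes $w$ by a bounded factor. All the comparisons below are therefore trivial at bounded scales.

Let $a$ be a boundary midpoint of a discrete domain, and let $W$ be the total turning of $\gamma$. Smirnov's observable is $F(p)=\sum w\,e^{-i\sigma W}$, summed over configurations with ends $a,p$. We put $F(a)=Z(a,a)=Z$. For each triangle with center $v$,
$$\sum_{p\sim v}(p-v)F(p)=0,\tag{2.1}$$
where the sum is over its three midpoints ([Sm], [DGPS, Section 4]). The only global input to the proof is that a simple loop turns by $\pm2\pi$, so overlaps are allowed.

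For arbitrary ends $u,v$ in the plane, fix a branch $\vartheta$ of $\arg(v-u)$ and put
$$\Theta=2\vartheta+\Delta_\gamma\arg\frac{\zeta-v}{\zeta-u}.\tag{2.2}$$
Here $\Delta_\gamma$ is the increment as $\zeta$ runs along $\gamma$ from $u$ to $v$. Thus $\Theta$ is the sum of the initial direction $\vartheta-\Delta_\gamma\arg(\zeta-u)$ and the final direction $\vartheta+\Delta_\gamma\arg(\zeta-v)$, while $W$ is their difference.

The quantity $\Theta$ is invariant under isotopies of the sphere which fix neighborhoods of the ends. Deleting an initial piece of $\gamma$ changes it by the turning of that piece. Suppose now that a polygon contains $v$ but not $u$, and fix the configuration outside it. It follows that *$\Theta$ agrees, up to an additive constant, with its value for the induced boundary condition.*

The same is true of $W$ when $u$ is on the boundary of a discrete domain. Indeed, the exterior arcs can be deformed to run along the polygon without passing the first entrance point. The initial direction is then constant.

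### 2.2. Monotonicity and crossings

In a simply connected region without ends, give the sites spins $\pm$ which change across strands. Condition on everything outside a set $\Lambda$ of sites. The result is a *spin measure*: there are boundary spins and a partition of $\partial\Lambda$, called the wiring, and the weight is $x^{\#\text{disagreeing edges}}n^{\#\text{clusters}}$. When ends are present, the wiring may join opposite spins. We therefore need a slight extension of the FKG inequality of [DGPS].

Write $\mu\preceq\mu'$ if the boundary spins are ordered and the following hold for all spin configurations $\tau\le\tau'$, with any one site of $\Lambda$ deleted:

- plus sites of $\tau$ which are connected for $(\tau,\mu)$ are connected for $(\tau',\mu')$;
- minus sites of $\tau'$ which are connected for $(\tau',\mu')$ are connected for $(\tau,\mu)$.

This relation persists under conditioning on ordered values.

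**Lemma 2.1.** *If $\mu\preceq\mu'$, then $\mu'$ dominates $\mu$ and $d\mu'/d\mu$ is increasing. If the wiring joins only equal spins, then $\mu$ satisfies the FKG lattice condition.*

*Proof.* The odds for a plus at a site are $x^{d_--d_+}n^{c_--c_+}$, where $d_\pm$ counts its neighbors of each sign and $c_\pm$ counts their distinct clusters. Suppose $k$ neighbors change from $\tau$ to $\tau'$. The first factor is multiplied by $x^{-2k}$.

Each unit increase of $c_+$ requires a maximal plus run of neighbors in $\tau'$ made entirely of changed sites. Each unit decrease of $c_-$ requires such a minus run in $\tau$. A run is of both kinds only if it is the whole neighborhood, so there are at most $k$ runs in total. The odds are therefore multiplied by at least $(nx^2)^{-k}\ge1$. This is Holley's criterion. The second claim follows by taking $\tau=\tau'$, and the third by taking $\mu=\mu'$. ∎

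In a domain with boundary ends $a,b$, color one boundary arc plus and the other minus. Closing the chord outside the domain gives a wiring which joins only equal spins. Let $b,b'$ lie on a straight piece of boundary, with $b$ giving the longer plus arc. Attach a collar of triangles, so that the boundary spins become conditioned sites. The lattice condition then gives:

> **(M)** The ratio $Z(a,b)/Z(a,b')$ increases if, away from that piece, the plus arc is pushed inward or lengthened, or the minus arc is pushed outward.

The same holds with $b$ and $b'$ summed over two disjoint intervals.

Let $\mu_A^-$ be the measure on a set $A$ whose exterior is minus and wired. By [DGPS, Theorem 1], an annulus $H_{2r}\setminus H_r$ contains a surrounding loop with probability at least $c$, whatever the loop configuration outside. Such a loop is flanked by circuits of both signs. We can chain circuits using FKG. Hence, under $\mu_A^-$, a plus path follows any curve of fixed shape inside $A$ with probability at least $c$. Wiring together the two sides of an annulus changes probabilities by a factor of at most $n$.

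**Lemma 2.2.** *Let $\mu$ be a spin measure on $\Lambda\subset A$. Suppose the sites of $\partial\Lambda\cap A$ are plus, and are wired whenever they are joined in $A\setminus\Lambda$. Then $\mu$, extended by plus, dominates $\mu_A^-$.*

*Proof.* By definition, $\mu_A^-(\,\cdot\mid +\text{ on }A\setminus\Lambda)\preceq\mu$. Apply Lemma 2.1 and FKG. ∎

Suppose two configurations satisfy this hypothesis with the same $\Lambda$. Starting from one side of $A$, explore the minus clusters of a sample of $\mu_A^-$ one site at a time, keeping both configurations above it. If the exploration stops at a separating plus path, that path is a wall in both configurations, and nothing beyond it has been examined. We call this the *wall coupling*.

**Lemma 2.3.** *Let $Q$ be a parallelogram. Suppose that a neighborhood of $Q$ of fixed shape contains no end, and that every site in it is free or conditioned to be plus. Then the number of strands crossing $Q$ has an exponential tail, uniformly in the exterior conditions.*

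*Proof.* Reveal the top-to-bottom strands from left to right. Every second one has a plus path on its right. By Lemma 2.2, this path is joined to the right side of $Q$ with conditional probability at least $c$, and then there is no further strand. ∎

A covering argument gives the same bound for the number of disjoint arcs whose diameter is comparable to the size of the region.

### 2.3. Factorization estimates

**Lemma 2.4.** *Consider an annulus, or a half-annulus resting on a straight wall, of fixed shape and without ends. For conditions $\iota,\xi$ on its two sides, with a given parity of ends inside, we have $Z(\iota,\xi)\asymp f(\iota)g(\xi)$ for some functions $f,g$.*

*Suppose that a full annulus encloses an even number of ends. Then prescribing the parity of the number of strands met by a fixed path across it changes $Z$ by a bounded factor.*

*Proof.* We begin with a general bound. Let $N$ be a simply connected region of fixed shape containing boundedly many straight monochromatic walls. Let $A_\pm\subset N$ be at distance comparable to the size of $N$ from the walls of sign $\mp$ and from the part of $\partial N$ which is not a wall. Let $E_\pm$ be the event that $A_\pm$ has sign $\pm$, and put $E=E_+\cap E_-$. We claim that $\mu(E)$ is independent of the exterior conditions, up to constants.

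Define $\mu^+$ by making all boundary sites off the walls plus, wiring all plus boundary sites together, and wiring minus sites only along walls. Define $\mu^-$ symmetrically. Then $\mu^-\preceq\mu\preceq\mu^+$.

Under $\mu^-$, with probability at least $c$, the set $A_+$ is enclosed by a plus circuit, possibly using plus walls. Inside the outermost one, the law dominates $\mu^+$. Hence $\mu^-(E_+)\ge c\mu^+(E_+)$, and likewise $\mu^+(E_-)\ge c\mu^-(E_-)$. Since $d\mu/d\mu^+$ is decreasing, FKG gives
$$c\le\frac{\mu(E_+)}{\mu^+(E_+)}\le\frac{\mu(E)}{\mu^+(E)}\le\frac{\mu(E_-)}{\mu^+(E_-)}\le\frac1c.$$
This proves the claim.

Now take a polygonal curve $\Gamma$ along the middle of the annulus or half-annulus. According to the parity, require it to be vacant, or vacant except at one specified midpoint. In the half-annulus, the claim shows that this event has comparable probabilities for all $\iota,\xi$. In the annulus, apply the claim first to one side of $\Gamma$ and then to the rest. The weight of the event factorizes across $\Gamma$, which proves the first assertion.

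In the even case the claim applies to each color of $\Gamma$ separately. Record the prescribed parity as a sign $e$. We get $Z(e)\asymp Z_{\rm in}(e_1)Z_{\rm out}(e_2)/P$ whenever $e_1e_2=e$, with the same number $P$ throughout. Multiplying the two relations for each $e$ gives $Z(+)^2\asymp Z(-)^2$. ∎

For a bounded condition $\iota$ with zero or two ends, put $\langle\iota\rangle=\lim_N Z_{H_N}(\iota)/Z_{H_N}$. The ratio is the mean of a bounded function of the boundary condition induced on a fixed hexagon. The wall coupling therefore shows that the limit exists and has the lattice symmetries. The limit also exists with the factor $e^{-i\sigma\Theta}$ inserted.

Lemma 2.4 lets us move ends. If $v,v'$ lie inside the annulus, then $Z(v,\xi)/Z(v',\xi)$ is independent of $\xi$ up to constants. After a bounded move, a half-turn exchanges $v$ and $v'$, so this ratio is $\asymp1$. Writing $q(r)=\langle u,v\rangle$ for two ends at distance $r$, we get
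$$q(r)\asymp q(r')\quad\text{when }r\asymp r'.\tag{2.3}$$
Similarly, moving an end from a straight wall to distance $d$ from it multiplies $Z$ by $\asymp h(d)$, for a function $h$ which also satisfies (2.3).

Consider a dilate of a fixed polygon. Let $v$ be at distance $d$ from its boundary. Let $b$ be a boundary midpoint within intrinsic distance $O(d)$ of $v$, and at distance $\gtrsim d$ from $a$ and the corners. Boundedly many moves give
$$Z(a,v)\asymp h(d)Z(a,b).\tag{2.4}$$
If $a,b$ are at intrinsic distance $r$, and at distance $\gtrsim r$ from the corners, we may move both into the bulk and compare with the plane. This gives
$$Z(a,b)/Z\asymp p(r):=q(r)/h(r)^2.\tag{2.5}$$

### 2.4. SLE bubbles

Put $\beta=8/\kappa-1\in[1,2)$. For $K\subset\overline{\mathbb D}$, let $d(K)=\sup_K|\zeta-1|$. If $\gamma_\theta$ is an $\mathrm{SLE}_\kappa$ in $\mathbb D$ from $1$ to $e^{i\theta}$, then [AK]
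$$\mathbb P[d(\gamma_\theta)>r]\lesssim(\theta/r)^\beta.\tag{2.6}$$
As $\theta\to0$, the law of $\gamma_\theta$ multiplied by $\theta^{-\beta}$ converges on each set $\{d>s\}$ to the *bubble measure* $\nu$ ([SW, Section 6], [Z]). This is a measure on simple loops in $\mathbb D\cup\{1\}$ through $1$. It gives positive mass to loops surrounding $0$, and no mass to loops through a given point of $\mathbb D$.

Consider random hulls $K$, each containing at most one distinguished loop with its interior. We say that they are *asymptotically a bubble* if there are numbers $u\to0$ such that:

- **(B1)** For every $s>0$, the law of $K$ on $\{d>s\}$, divided by $u$, converges to $\nu$. Here $d$ converges, and the interior of the loop and the complement of $K$ converge to the two sides of the bubble in the Carathéodory sense.
- **(B2)** $\lim_{s\to0}\limsup u^{-1}\mathbb E[d^2;\,d\le s]=0$.

**Proposition 2.5** ([SW, Sections 4, 6 and 7]). *For a $\mathrm{CLE}_\kappa$ in $\mathbb D$, let $K_\varepsilon$ be the hull formed by $B(1,\varepsilon)\cap\mathbb D$ and the outermost loops meeting it, with the largest loop distinguished. Given $K_\varepsilon$, its complementary components carry independent copies of $\mathrm{CLE}_\kappa$. As $\varepsilon\to0$, $K_\varepsilon$ is asymptotically a bubble.*

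Here (B2) also follows from (B1). By scaling in the half-plane, the tail of $d/\varepsilon$ is comparable to a regularly varying function of index $-\beta>-2$.

Let $f$ map $\mathbb D$ conformally onto the component of $0$ in $\mathbb D\setminus K$, with $f(0)=0$ and $f'(0)>0$. If $|\zeta-1|\ge r\ge2d(K)$ and $r\le1$, the radial Loewner equation gives
$$|f^{-1}(\zeta)-\zeta|\le C_rd^2,\qquad 1-|f^{-1}(\zeta)|\ge(1-C_rd^2)(1-|\zeta|).\tag{2.7}$$
These maps contract the hyperbolic metric and send each centered disc into itself. Hence deleting factors with small $d$ from a composition $f_1\circ\cdots\circ f_j$ changes it by $O(\sum d^2)$ on compact sets, where the sum is over the deleted factors.

## 3. Proofs

In Section 3.1 we identify the outermost loops around finitely many points, assuming Proposition 3.1 on a single chord. That proposition is proved in Sections 3.2–3.5. We bound the antiholomorphic part of the observable, first in the plane and then under any boundary condition, and use this bound in polygons and in rough domains. Section 3.6 concludes the proofs of Theorems 1.1 and 1.2.

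### 3.1. Loops from bubbles

In this subsection, domains $\Omega_\delta$ are planar, have mesh $\delta\to0$, are uniformly bounded, and contain a fixed disc about a point $z$. The map $\varphi_\delta:\Omega_\delta\to\mathbb D$ is conformal, with $\varphi_\delta(z)=0$.

**Proposition 3.1.** *If the images of the boundary ends converge to distinct points $a,b$, then the image of the chord converges in law to $\mathrm{SLE}_\kappa$ in $\mathbb D$ from $a$ to $b$.*

We defer the proof to Section 3.5. By compactness, the approximation is uniform in the domain. It is also uniform as $a$ and $b$ merge, since by Lemma 2.1 the chord cutting off a short arc is enclosed by the chord cutting off a longer one.

Given points $z_1,\dots,z_k$, record which of them lie in the same outermost loop. For each $j$, record also the normalized conformal map from $\mathbb D$ onto the interior of the outermost loop around $z_j$, using a constant map if there is no such loop. With locally uniform convergence, these *loop data* lie in a compact space.

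**Proposition 3.2.** *If $\Omega_\delta\to\Omega$ in the Carathéodory sense and $z_1,\dots,z_k\in\Omega$, then the loop data converge in law to those of $\mathrm{CLE}_\kappa$ in $\Omega$.*

The main step is a lattice counterpart of Proposition 2.5.

**Lemma 3.3.** *There is an exploration of the model in $\Omega_\delta$ which traces only outermost loops and leaves simply connected unexplored components with vacant boundaries. The image of its hull under $\varphi_\delta$ is asymptotically a bubble, uniformly in the domain.*

*Proof.* Fix $\varepsilon$ and take $\delta$ small. Call $|\varphi_\delta(\cdot)-1|$ the *radius* of a point. Follow the curve $\varphi_\delta^{-1}[1-\varepsilon,1)$ inward from the boundary, perturbed to avoid sites. Examine each new triangle on it which is not enclosed by a loop already traced. If the triangle contains an arc, trace that loop.

Each triangle examined from the curve has a vacant edge in the gasket, so only outermost loops are traced. During the tracing, the rest of the loop is the chord in one of the unexplored components. Let $\tau_r$ be the first time the examined set reaches radius $r$.

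*Step 1: One loop passes two consecutive radii.* Choose a constant $K$ so large that all paths from radius $\varepsilon$ to radius $K\varepsilon$ cross one Euclidean annulus of ratio $2$. This is possible by extremal length, centering the annulus on a shortest separating crosscut [KS, Section 2.2].

By Koebe distortion and Lemma 2.2, a minus circuit surrounds $\varphi_\delta^{-1}[1-2K\varepsilon,1-\varepsilon]$ with probability at least $c_1>0$. The outermost loop around that circuit is traced, so $\tau_{2K\varepsilon}<\infty$.

By Lemma 2.3, we may fix $M$ so that more than $M$ loops cross the annulus with probability at most $c_1/2$. Put $r_i=(1+i/M)K\varepsilon$ for $0\le i\le M$. By the pigeonhole principle, there is an $i<M$ for which
$$\mathbb P[\tau_{r_i}\text{ and }\tau_{r_{i+1}}\text{ occur on the same loop}]\ge c_1/(2M).\tag{3.1}$$
Our exploration stops following the curve at $\tau_{r_i}$, or when the curve is exhausted, and then completes the current loop.

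*Step 2: The ends are separated.* At $\tau_{r_i}$, uniformize the unexplored component of $z$, with the same argument of the derivative at $z$. The new map differs from $\varphi_\delta$ by $O(\varepsilon)$. Let $\theta$ be the angular distance between the images of the two ends of the unfinished loop. Set $\theta=0$ if the loop continues in another component or if $\tau_{r_i}=\infty$. Then $\theta\le C\varepsilon$.

To reach radius $r_{i+1}$, the chord must have diameter at least $c(M)\varepsilon$ in the new coordinates. On $\{\theta\le\eta\varepsilon\}$, Proposition 3.1 and (2.6) bound the probability of this by $C(M)\eta^\beta+o(1)$. For a small constant $\eta$, (3.1) therefore gives $\mathbb P[\theta>\eta\varepsilon]\ge c_1/(4M)$. Hence
$$u:=\mathbb E[\theta^\beta]\asymp\varepsilon^\beta.$$

*Step 3: Conclusion.* The hull consists of a part of radius $O(\varepsilon)$ and the region cut off by the chord. Proposition 3.1 and the definition of $\nu$ give (B1) as $\delta\to0$ and then $\varepsilon\to0$. By (2.6),
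$$\mathbb E[d^2;\,d\le s]\lesssim\varepsilon^2+us^{2-\beta}+o(1).$$
Since $\beta<2$, we have $\varepsilon^2=o(u)$, which gives (B2). Finally, let $\varepsilon=\varepsilon(\delta)$ tend to zero slowly enough. ∎

*Proof of Proposition 3.2.* Let $\Delta_k$ be the supremum of
$$\limsup_{\delta\to0}\big|\mathbb E_{\Omega_\delta}[G]-\mathbb E^{\rm CLE}_\Omega[G]\big|$$
over all convergent sequences of domains, all choices of at most $k$ points, and all continuous $[0,1]$-valued functions $G$ of the loop data. Then $\Delta_0=0$. It suffices to show that
$$\Delta_k\le(1-c_k)\Delta_k+c_k\Delta_{k-1}\quad\text{for some }c_k>0.\tag{3.2}$$

Take $z=z_1$. Rotate the disc so that the images of all the points are at distance at least $1/k$ from $1$. Apply Lemma 3.3, map the remaining component of $0$ back to $\mathbb D$ by the normalized map $f_1^{-1}$, and repeat.

Stop at the first step $N$ for which $\sum_{j\le N}d_j^2>s_k$. By (2.7), we can choose $s_k>0$, depending only on $k$, so that before this step the marked points stay at distance $1/(2k)$ from $1$. They also stay in a compact subset of $\mathbb D$, and the conformal radius at $z$ stays bounded below. Perform the same procedure on the CLE, using Proposition 2.5.

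In either procedure, let step $j$ last for a time equal to its normalizing number $u_j$, which is determined by the past. By (B1), the hulls with $d>s$ converge to a Poisson process with intensity $dt\otimes\nu|_{\{d>s\}}$. By (B2) and the observation after (2.7), the smaller hulls may be discarded as $s\to0$, both from $\sum d_j^2$ and from the composition.

The limit of $\sum d_j^2$ is a driftless subordinator with infinite Lévy measure, so it jumps strictly over $s_k$. Therefore the pair
$$(f_1\circ\cdots\circ f_{N-1},\ K_N)$$
has the same limit $(\Phi,e)$ in both procedures. The bubble $e$ surrounds $0$ with a probability $c_k>0$ which depends only on $s_k$.

Almost surely $e$ misses the images of the marked points. For the points inside it, the loop data converge to values determined by $(\Phi,e)$. The other points lie in one unexplored component, which converges to the image of the exterior side of $e$. It carries a fresh $O(n)$ model in one procedure and a fresh CLE in the other.

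Couple the procedures so that their limits agree. The conditional expectations of $G$ then differ asymptotically by at most $\Delta_k$, and by at most $\Delta_{k-1}$ when $e$ surrounds $0$. Fatou's lemma gives (3.2). ∎

### 3.2. Reflection positivity

An *insertion* $O$ at a site places an end on one of the six edges at that site. It carries a complex coefficient depending on the edge, and we sum over the choices. The important example is $B$, whose coefficient at a midpoint $p$ is $e^{2i\theta_p}$, where $\theta_p$ is the direction of the honeycomb edge through $p$.

A *state* $V$ consists of the following data in the open upper half-plane:

- finitely many boxes;
- exactly one end, belonging to a box or to an insertion;
- optionally, the sign $(-1)^j$, where $j$ counts the strands crossing a given path.

The path may be finite, or may end in a horizontal ray to the right. We pair states only if both or neither have such a ray. Two rays can be joined up, so their product is the sign of a finite path.

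Let $\overline V$ be the mirror image of $V$, with conjugated coefficients. Orient $\gamma$ from the lower end to the upper one, and take $\vartheta\in(0,\pi)$ in (2.2). Put
$$(V,V')=\big\langle\,\overline V\,V'\,e^{-i\sigma(\Theta-\pi)}\big\rangle.$$

**Lemma 3.4.** *This form is positive semidefinite. The translations $S$ by $e^{i\pi/3}$ and $U$ by $1$ act on the resulting Hilbert space as a normal contraction and a unitary operator. The translation $T$ by $i\sqrt3$ equals $S^*S$.*

*Proof.* Work in $H_N$. Draw a *tail* passing over all strands. It runs from the upper end $v$ horizontally to the right, down outside $H_N$, and horizontally back to the lower end $u$.

Let $c_v,c_u$ be the signed numbers of upward crossings of the two horizontal pieces by $\gamma$. Let $\vartheta_v,\vartheta_u\in(0,2\pi)$ be the directions in which $\gamma$ points away from its ends. Then (2.2) reads
$$\Theta-\pi=(\vartheta_v-\pi)+(\vartheta_u-\pi)+2\pi(c_v-c_u).$$
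The first two terms give local phases, which are conjugated by reflection.

The loops, the path and the tail form a diagram of an unlink. Its writhe is $\pm(c_v-c_u)$, because no loop separates the ends. Put $A=ie^{i\pi/(2m)}$, so that
$$-A^2-A^{-2}=n,\qquad -A^3=e^{2\pi i\sigma}.$$
The Kauffman bracket [K] resolves each crossing in the two possible ways, with coefficients $A^{\pm1}$, and gives each circle weight $n$. On an unlink diagram it equals $n^{\#\text{components}}(-A^3)^{\text{writhe}}$. After replacing $A$ by $\overline A$ if necessary, our diagram thus has bracket
$$n^{1+\#\text{loops}}\,e^{-2\pi i\sigma(c_v-c_u)}.$$

Fix the occupied midpoints on the real axis. Resolving the crossings turns the upper half into a linear combination of planar pairings of these points and the tail. Reflection exchanges $A$ with $A^{-1}=\overline A$, so a mirror image has conjugate coefficients. The halves are glued by the matrix $n^{\#\text{circles}}$, indexed by pairs of pairings. This matrix is positive semidefinite for $n=2\cos(\pi/m)$ and for $n=2$, by positivity of the Jones trace [J]. This proves the first claim.

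By translation invariance, $U$ is unitary and $S^*$ is translation by $e^{2\pi i/3}$. So $S=US^*$ and $T=S^*S=SS^*$. By Lemma 2.4 and (2.3), $(V,T^tV)$ grows at most polynomially. Repeated use of Cauchy–Schwarz gives
$$(V,TV)\le\|V\|^{2-2^{1-j}}(V,T^{2^j}V)^{2^{-j}}.$$
Letting $j\to\infty$ shows that $\|S\|\le1$. ∎

**Lemma 3.5.** *An insertion at height $r$ has norm $O(1)$. The insertion $B$ at height $r$ has norm $O(r^{-1/2})$.*

*Proof.* The first assertion holds because $S$ is a contraction. For the second, let $C(\lambda)$ be the correlation of $B$ at $0$ and $B$ at $\lambda$, with the phase $e^{-i\sigma(\Theta-\pi)}$. Let $V$ be $B$ at $e^{i\pi/3}$. The numbers
$$a_t=C(i\sqrt3\,t)=(V,T^{t-1}V)$$
are the squared norms in question. They are nonnegative and decreasing.

Rotation by $-\pi/3$ lowers $\Theta$ by $2\pi/3$ and multiplies each of the two coefficients by $e^{-2\pi i/3}$. Also $(1+e^{i\pi/3})t=i\sqrt3+3+(t-2)(1+e^{i\pi/3})$. Hence, for $t\ge2$,
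$$e^{2\pi i(\sigma-2)/3}a_t=C\big((1+e^{i\pi/3})t\big)=\big(V,U^3(US)^{t-2}V\big).$$

On the joint spectrum, write $S=se^{i\phi/3}$ with $0\le s\le1$. If $s>0$, the relation $S=US^*$ gives $US=se^{i\phi}$ and $U^3=e^{2i\phi}$. For $0\le y<1$,
$$\operatorname{Re}\frac{e^{2i\phi}}{1-ye^{i\phi}}\ge-\frac{|e^{2i\phi}-1|}{|1-ye^{i\phi}|}\ge-4.$$
The part of the spectrum with $s=0$ contributes only a bounded term at $t=2$. Summing the geometric series, we get
$$\cos\frac{2\pi(\sigma-2)}3\,\sum_{t\ge2}y^{t-2}a_t\ge-4\|V\|^2.$$
The cosine is negative. Thus $\sum a_t<\infty$, and $a_t=O(1/t)$ by monotonicity. ∎

### 3.3. Arbitrary boundary conditions

Fix an insertion $O$ at the origin, and put $Y=Oe^{-i\sigma\Theta}$. For a boundary condition $\xi$ on $H_R$ with one end, let $\mathbb E^\xi$ refer to the positive weights, with the other end on any of the six edges at the origin. Define
$$\rho(R)=\max_\xi|\mathbb E^\xi Y|.$$
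By Section 2.1, $\rho(R)$ bounds the conditional mean of $Y$ given any configuration outside $H_R$. In particular, $\rho$ is decreasing.

**Proposition 3.6.** *We have $\rho(R)\lesssim R^{-\Delta}q(R)^{-1/2}$, with $\Delta=0$ for every insertion and $\Delta=1/2$ for $B$.*

*Proof.* Suppose not. Take arbitrarily large $R$ at which $\rho(R)R^\Delta q(R)^{1/2}$ is a record, with the records tending to infinity. By (2.3), there is a constant $\chi$ such that
$$\rho(r)\le C(R/r)^\chi\rho(R)\qquad(r\le R).\tag{3.3}$$
All parameters below are independent of $R$. We will replace a maximizing $\xi$ by two boxes in the plane, and then move both to one side of the origin.

*Step 1: A thin parallelogram.* Let $\Pi$ be a centered lattice parallelogram of length $R$, with horizontal sides at heights $\pm\ell$. Here $\ell=\varepsilon R$ and $\varepsilon\ll\eta\ll1$. Condition $\partial\Pi$ to be vacant within distance $\eta R$ of the points $\pm R/2$.

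Apply the wall coupling outward from these two points, between radii $2\eta R$ and $R/8$. The conditioned and unconditioned configurations agree outside common circuits, except with probability $O(\eta^c)$. The mean of $Y$ therefore changes by $O(\eta^c)\rho(R/4)$. Fix $\eta$ so that this is at most $\rho(R)/4$. Then fix $\varepsilon$ so that $\varepsilon^{-\chi}e^{-c\eta/\varepsilon}$ is small.

Now condition on the exterior of $\Pi$. Let $J$ be the number of exterior arcs joining its top to its bottom. Each has diameter $\gtrsim\eta R$, and contains a piece of such diameter away from the origin and $\partial H_R$. So $J$ is tight by Lemma 2.3.

The event $\{J>j\}$ contributes at most $\mathbb P[J>j]\rho(\ell)$ to the mean. For a large constant $j$, there is thus a boundary condition $\xi'$ on $\Pi$ with $J\le j$ and $|\mathbb E^{\xi'}Y|\ge\rho(R)/2$. After a half-turn, assume that its unpaired point is on top.

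*Step 2: Two boxes.* Place boxes $X_+$ above and $X_-$ below $\Pi$, each of height $R$, and extend them to the right by $(j+1)KR$. Give them the occupied midpoints of $\xi'$. Draw the top-to-top pairs in $X_+$ and the bottom-to-bottom pairs in $X_-$. Join the remaining $J$ pairs, in nested order, to $J$ new pairs of facing midpoints, spaced $KR$ apart along the extension.

Let $E$ be the event that an even number of strands cross the left side of $\Pi$. On $E$, facing walls have the same color near both short sides of $\Pi$ and throughout the extension. By Lemma 2.2, a stretch of length $t$ between such walls is closed by a transversal wall, except with probability $O(e^{-ct/\ell})$.

For large $K$, each new midpoint is therefore joined to the facing one with high probability. This reproduces the pairing $\xi'$. Next apply the wall coupling inward along the two vacant stretches of $\Pi$. It couples this model with the model in $\Pi$, so that they agree between two transversal walls. The error in the mean of $Y$ is at most
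$$C\big(je^{-cK/\varepsilon}+e^{-c\eta/\varepsilon}\big)\rho(\ell).$$
Hence the mean of $Y$ given $X_+,X_-,E$ has modulus at least $\rho(R)/4$.

By Lemma 2.4 there are numbers $w_\pm$ with the following property. In any arrangement of fixed shape, adding $X_-$ multiplies the total weight by $\asymp w_-$, and substituting $X_+$ for a point end multiplies it by $\asymp w_+$. The same lemma shows that $E$ has probability at least $c$.

Write $\mathbf 1_E=(1+\mathsf s)/2$, where $\mathsf s$ is the sign of a path joining the boxes. For $k=0$ or $k=1$, the quantity
$$\mathcal K(\lambda)=\big|\langle Y\,X_-\,(X_++\lambda)\,\mathsf s^k\rangle\big|$$
then satisfies
$$\mathcal K(0)\gtrsim\rho(R)\,w_+w_-\,q(R).\tag{3.4}$$
Changing the path changes $\mathsf s$ only by a deterministic sign. When a lattice line separates the boxes, we may thus split $\mathsf s$ into the signs of two rays.

*Step 3: Norms.* Take a lattice line as mirror, in an arrangement of fixed shape. Bounding phases by one shows that the state $X_+$ has norm $\lesssim w_+q(R)^{1/2}$. Likewise, a state made of both boxes has norm $\lesssim w_+w_-q(R)^{1/2}$. We claim that the state $V$ made of $O$ and $X_-$ satisfies
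$$\|V\|^2\lesssim\rho(R)^2\,w_-^2\,q(R).\tag{3.5}$$
This requires a gain of $\rho$ at both insertions simultaneously.

Reveal everything outside the hexagons of radius $r=\ell/10$ about the two insertions. Continue inward through dyadic annuli about the origin, until an annulus $H_{2s}\setminus H_s$ is crossed by at most $j'$ strands. By Lemma 2.3, we can fix $j'$ so that each annulus fails with conditional probability at most $2^{-\chi-1}$.

The configuration in $H_s$ determines a pairing $\pi$ of the crossing strands, with one strand left over. Its interaction with the other hexagon is a factor $n^ie^{2\pi i\sigma l}$, with integers $0\le i\le j'$ and $l$. This factor depends only on $\pi$ and on the configuration in the other hexagon.

Since $\sigma$ is rational, the latter configurations fall into boundedly many classes with the same interaction. The conditional sum thus has the form $\Psi M\Psi'$. Here $M$ belongs to a finite list of matrices, and we keep only the rows and columns which occur.

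Let $Z_1,Z_2$ be the positive weights of the two hexagons without the interaction. The definition of $\rho$, applied to each column and each row, gives
$$\|\Psi M\|_\infty\le n^{j'}\rho(s)Z_1,\qquad\|M\Psi'\|_\infty\le n^{j'}\rho(r)Z_2.$$
Choose a generalized inverse with $M=MM^+M$. Then
$$|\Psi M\Psi'|=|(\Psi M)M^+(M\Psi')|\lesssim\rho(s)\rho(r)Z_1Z_2.$$
The full positive weight is at least $Z_1Z_2$. Averaging over $s$ and using (3.3) proves (3.5).

*Step 4: Moving a box.* Suppose that a lattice line with normal $e$, $|e|=\sqrt3$, separates $X_++\lambda$ from $X_-\cup\{0\}$, with clearance $\ell/3$ on each side. Put $t=\lfloor\ell/20\rfloor$. Let $V'$ be the state $X_++\lambda-te$, and let $T$ be translation by $e$. Then
$$\mathcal K(\lambda+kte)=|(V,T^{(k+1)t}V')|.$$

Given $\zeta>0$ and $k_0$, the Weierstrass theorem gives a polynomial within $\zeta$ of $y$ on $[0,1]$ which has no terms of degree $\le k_0$. Substitute $y=T^t$ and use Step 3. For some $k_1$,
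$$\mathcal K(\lambda)\le C\zeta\,\rho(R)w_+w_-q(R)+C'\max_{k_0\le k\le k_1}\mathcal K(\lambda+kte),\tag{3.6}$$
where $C$ does not depend on $\zeta$ or $k_0$.

Apply (3.6) three times, in the directions $i$, $e^{i\pi/6}$ and $e^{-i\pi/6}$. Consecutive directions make an acute angle. So a large $k_0$ at one stage provides the separating line for the next. After the third stage, both boxes lie below height $-\ell$. Choose each $\zeta$ after the earlier constants, so that the errors total at most half the lower bound in (3.4).

In the remaining terms, a horizontal line separates $O$ from both boxes. Cauchy–Schwarz and Lemma 3.5 bound these terms by $CR^{-\Delta}w_+w_-q(R)^{1/2}$. Hence $\rho(R)R^\Delta q(R)^{1/2}$ is bounded along the records, a contradiction. ∎

### 3.4. Polygons

**Proposition 3.7.** *Let $P$ be a discrete domain with all angles at most $2\pi$, and let $a\in\partial P$ not be a corner. Let $\psi$ map $P$ onto the upper half-plane, with $\psi(a)=\infty$. In $LP$, suppose $a_L/L\to a$. Then the measure $\sum_bZ(a_L,b)\delta_{b/L}$ on the boundary, normalized to have mass one, converges to a multiple of $|\psi'|^\sigma|dz|$.*

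*Proof. Step 1: A lower bound on $p$.* As in [DCS, DGPS], sum (2.1) over an equilateral triangle of side $r$, with $a$ in the middle of its base. The real part is
$$\cos\frac{(1-\sigma)\pi}3\sum_{b\ \text{off the base}}Z(a,b)=Z+\cos(\pi\sigma)\sum_{b\ne a\ \text{on the base}}Z(a,b).$$

The terms on the left are $\lesssim p(r)Z$. Away from the corners, this is (2.5). For $b$ near a corner, compare it with the middle $b'$ of its side, coloring the corner minus. Push the minus arc outward so that the side continues straight past the corner. By (M), this increases $Z(a,b)/Z(a,b')$, and the new ratio is bounded by (2.4).

Thus $rp(r)\gtrsim1+\sum_{s\le r/4}p(s)$. Using this twice gives
$$rp(r)\gtrsim\log r.\tag{3.7}$$

*Step 2: Contour integrals.* Work in $LP$. Let $\mathcal M=\sum_bZ(a,b)$, including $b=a$. For a site $f$ at distance $d$ from the boundary, put $B(f)=\sum_{p\sim f}e^{2i\theta_p}F(p)$. Proposition 3.6, (2.4) and (3.7) give
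$$|B(f)|\lesssim(dp(d))^{-1/2}Z(a,b),\qquad|F(p)|\lesssim d^{1/2}Z(a,b)\quad(p\sim f),$$
for each of $\gtrsim d$ boundary midpoints $b$ within distance $O(d)$. Average over these $b$, and then sum over dyadic ranges of $d$. By (3.7),
$$\sum_f|B(f)|=o(L\mathcal M),\qquad\sum_p|F(p)|\lesssim L^{3/2}\mathcal M.\tag{3.8}$$

Let $g$ be holomorphic in $P$, with bounded first and second derivatives. Multiply (2.1) by $g(v/L)$ and sum over triangles. An interior midpoint contributes
$$-\frac{e^{2i\theta_p}}{6L}\,g'(p/L)F(p)+O(L^{-2})|F(p)|.$$
Replace $g'(p/L)$ by its average at the two adjacent sites. By (3.8), the interior sum is $o(\mathcal M)$. Therefore
$$\sum_{b\ne a}g(b/L)e^{i(1-\sigma)W_b}Z(a,b)-g(a)Z=o(\mathcal M),\tag{3.9}$$
where $W_b$ is the turning of any chord from $a$ to $b$.

*Step 3: Identification.* Let $\varphi:\mathbb D\to P$ be conformal, with $\varphi(1)=a$. If the corner $\varphi(\zeta_j)$ has angle $\pi\alpha_j$, then
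$$\varphi'(\zeta)=C\prod_j(1-\zeta/\zeta_j)^{\alpha_j-1}.$$
Take a subsequential limit of the complex measures in (3.9), divided by $\mathcal M$, and pull it back to a measure $\lambda$ on the circle.

The measure $\lambda$ annihilates polynomials whose derivatives vanish to a sufficiently high order at each $\zeta_j$. These are dense in the disc algebra, since no nonzero combination of boundary derivatives is a bounded functional. By the F. and M. Riesz theorem, $d\lambda=G\,d\zeta$ with $G\in H^1$.

At a corner, the two phases in (3.9) differ by less than $\pi$. Near $a$, all three phases have negative real part. Since $\lambda$ has no atoms, the limit of the positive measures has no mass at these points. That limit is therefore $|\lambda|$.

The pullback of $(\psi')^\sigma dz$ is a constant multiple of $G_0\,d\zeta$, where
$$G_0=(1-\zeta)^{-2\sigma}(\varphi')^{1-\sigma}.$$
Its boundary argument is also $(1-\sigma)W_b$ plus a constant. Moreover, $1/G_0\in H^1$, because $\alpha_j\le2$. So $G/G_0\in H^{1/2}$ has constant argument on the circle. Such a function is constant [NN]. ∎

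### 3.5. Rough domains

We return to planar domains $\Omega$ of mesh $\delta$, as in Section 3.1. Suppose that $\Omega$ agrees with a half-plane near a horizontal boundary segment $S$. Suppose also that this neighborhood excludes $a$, and is joined to $z$ by a corridor of fixed width. For disjoint intervals $I,I'$ compactly contained in $S$, put
$$\mathcal R=\frac{\sum_{b\in I}Z(a,b)}{\sum_{b\in I'}Z(a,b)},\qquad\mathcal R_0=\frac{\int_I|\psi'|^\sigma}{\int_{I'}|\psi'|^\sigma},$$
where $\psi$ maps $\Omega$ onto the half-plane and $\psi(a)=\infty$.

**Lemma 3.8.** *As $\delta\to0$, $\mathcal R-\mathcal R_0\to0$ uniformly over such domains.*

*Proof.* By symmetry between $I$ and $I'$, an upper bound suffices. Choose the colors so that $I$ gives the longer plus arc. We will push the plus arc inward and the minus arc outward, onto new sheets, to obtain a polygon. We pass freely to subsequences.

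*Step 1: Unfolding.* Take a coarse sublattice of spacing about $1/k$, with $S$ on one of its lines. Among the coarse triangles whose closures lie in $\Omega\cup S$, let $D'$ be the edge-connected component of $z$. It is a Jordan polygon.

From each coarse vertex of $\partial D'\setminus S$, follow each coarse edge leaving $\overline{D'}$. If that edge meets $\partial\Omega$, call its initial piece a *pin*, and call the first meeting point its *tip*. Since $\Omega$ is simply connected, every edge of $\partial D'$ touches a pin or $S$.

Start from the plus end of $S$. Follow $\partial D'$ to the first pin whose tip is on the minus arc, and then follow that pin. Call the resulting crosscut $\Gamma$, and make it plus. By the Beurling estimate, its endpoint is close to $a$ in harmonic measure.

The remaining part of $\Omega$ consists of $D'$ and finitely many pockets. Each pocket is cut off by two consecutive pins and the piece of $\partial D'$ between them, which we call a *window*. The last pocket has one pin and ends at $S$.

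For each pocket, take a large coarse hexagon, delete $\overline{D'}$ and the pins of that pocket, and pass to the universal cover of the component containing the pocket. Attach this sheet in place of the pocket, along the window and pins. This gives a simply connected surface $\Sigma$ containing the pockets. Apart from $\Gamma$ and $S$, its boundary is minus. Truncate the sheets anywhere beyond the pockets. By (M), these operations increase $\mathcal R$.

*Step 2: Reduction to a fixed polygon.* Fix $k$, and assume that $D'$ has a fixed shape and that the tips converge. Cut each sheet after $M$ turns around $D'$. Around each limiting tip take a small lattice hexagon, and delete the components of its preimage which touch the tip. Keep the component $\Sigma'$ containing $S$.

If a deleted piece touches $\Gamma$, make its boundary plus. Lengthen the plus arc slightly so that it ends away from corners. These changes increase $\mathcal R$.

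Give all other deleted pieces minus boundaries. As $M$ grows and the hexagons shrink, each such piece is separated from $S$ and $\Gamma$ by arbitrarily many corridors of fixed shape with minus walls. The wall coupling shows that deleting the piece has a vanishing effect on the boundary condition induced on a fixed neighborhood of $S$.

Now $Z(a,b)/Z(a,b')$ is the mean of a function of this boundary condition. That function is bounded above and below by Section 2.3. So these deletions change $\mathcal R$ by a factor arbitrarily close to one.

We may choose the hexagons on a refinement of the coarse lattice. Along a subsequence, $\Sigma'$ is then a dilate of a fixed polygon with angles at most $2\pi$. Proposition 3.7 applies to it.

*Step 3: Comparing the conformal maps.* It remains to show that the values of $\mathcal R_0$ in $\Sigma'$ and $\Omega$ differ by $o(1)$ as $k\to\infty$. Run the same Brownian motion from $z$ in both, until it leaves $D'\cap\Sigma'$. We claim that in either surface, with probability $1-o(1)$, it then hits the boundary before moving distance $k^{-1/2}$. In $\Omega$ this is the Beurling estimate.

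In $\Sigma$, start at a point $y$ of a pin or window. Only boundedly many sheets are accessible within distance $10/k$. So there is a ring about $y$, with radius between $5/k$ and $10/k$ and width $c/k$, which avoids tips, coarse vertices and tangencies with coarse edges.

The first component of its preimage that the motion enters is either a closed ring, or a strip of length $O(1/k)$ ending on $\partial\Sigma$. A closed ring would bound a disc in $\Sigma$ projecting bijectively onto a round disc. That disc would contain the short path from $y$ to a tip or to $S$, which is impossible. Hence the motion is killed within distance $10/k$ with probability at least $c$.

If it survives, apply the Beurling estimate in $D'$ or in the current sheet. With probability $1-o(1)$, it reaches the boundary, a pin or a window within distance $k^{-3/4}$. Repeating the attempt proves the claim.

A path of small diameter in $\Sigma$ between points of $\overline{D'}\cup\Gamma$ can be replaced by one in $\Omega$, by shortcutting its excursions along the pins and windows. Another use of the Beurling estimate now shows that the plus arc, and each subinterval of $S$, have the same harmonic measure in the two surfaces up to $o(1)$. By Schwarz reflection across $S$, these quantities determine $\mathcal R_0$ continuously. ∎

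*Proof of Proposition 3.1.* We first check Condition G2 of [KS]. This requires that, after any initial segment, the chord is unlikely to cross a wide annulus within components which do not separate its tip from its target. Each such component has walls of a single color, so Lemma 2.2 gives the bound.

By [KS, Theorem 1.5 and Corollary 1.7], the images of the chords are tight, their limits are Loewner curves, and their driving functions converge jointly with them.

Suppose first that the target lies in a straight segment $S$ as above. Sample it from an interval $I'$ with probabilities proportional to $Z(a,b)$. The ratio $\mathcal R$ in the unexplored domain is then a martingale as the chord grows, until the chord nears $S$. Let $I'$ shrink slowly to a point, and map to the half-plane with that point at infinity.

Let $g_t$ and $W_t$ be the limiting Loewner maps and driving function. Stop when $t+|W_t|$ reaches a given level. By Lemma 3.8, for all large real $y$,
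$$\Big(\frac{y^2g_t'(y)}{(g_t(y)-W_t)^2}\Big)^\sigma=1+\frac{2\sigma W_t}y+\frac{\sigma\big((2\sigma+1)W_t^2-6t\big)}{y^2}+O(y^{-3})$$
is a bounded martingale. As in [CDHKS], Lévy's theorem shows that $W$ is a Brownian motion of speed $6/(2\sigma+1)=\kappa$.

For a general target, choose a point $b^+$ of the minus arc of $\partial\mathbb D$. Take an interior point whose image is very close to $b^+$. Delete a small triangle there, together with a lattice path to the nearest boundary point, and color the new boundary minus.

By the Beurling estimate, the deleted set is separated from the plus arc by many annuli with only minus walls. The wall coupling shows that the law of the chord changes arbitrarily little. Now move the target to a side of the triangle, sampling it as above. This lengthens the plus arc, so it moves the chord monotonically. The first case applies to the new chord.

Letting $b^+\to b$, we find that any limit $\gamma$ can be coupled to lie weakly on one side of an $\mathrm{SLE}_\kappa$ from $a$ to $b$. Exchanging the colors gives an $\mathrm{SLE}_\kappa$ on its other side. These two simple curves are ordered and have the same law, so they coincide. The Loewner curve $\gamma$ therefore equals them. ∎

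### 3.6. The scaling limit and the gasket dimension

*Proof of Theorem 1.1.* Regard the sites outside $\Omega_\delta$ as plus. By Lemma 2.3, for each $\eta$ the number of disjoint arcs of diameter $\eta$ is tight. Hence the loop collections are tight [AB].

Consider first the outermost loops. Pass to an almost surely convergent subsequence, including the loop data of all rational points of $D$. By Proposition 3.2, the limiting data are those of a $\mathrm{CLE}_\kappa$. We must exclude thin loops and thin parts of loops, which these data do not detect.

By Lemma 2.2, a fixed point of $\partial D$ lies on no nonconstant limiting loop. Thus no such loop has a nonconstant arc in $\partial D$. We claim that every macroscopic arc passes within $O(\delta)$ of a macroscopic disc inside its loop.

Such an arc crosses a small rational parallelogram $Q\subset D$ between two opposite sides, say top and bottom. Widen $Q$ horizontally, and reveal the strands crossing the wider parallelogram from left to right. Their number is tight. Consider one lying in $Q$, and let $\pi$ be the monochromatic path on its right. Slide a disc along the midline from the right until it touches $\pi$, at a point $y$.

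Apply Lemma 2.2 in many disjoint annuli about $y$, counting the sites left of $\pi$ as having its color. With probability tending to one as $s\to0$, some annulus of radius at least $s$ contains a circuit of that color. Together with $\pi$, it encloses a disc of radius $s/2$ tangent at $y$. If $\pi$ is on the inner side of its loop, this disc is inside the loop. The same argument applies from the right. This proves the claim, and we include the radii of these discs in the coupling.

In particular, each macroscopic outermost loop surrounds a rational point. Its interior $U_\delta$ converges in the Carathéodory sense to the interior $U$ of a CLE loop. Since the data record which points share a loop, all the discs just found for this loop have limits in $U$. For the same reason, distinct loops correspond to distinct CLE loops.

Suppose that the conformal maps $\mathbb D\to U_\delta$ were not equicontinuous on the circle. There would be arcs of diameter at least $\eta$ with harmonic measure tending to zero. By Wolff's lemma [P, Section 2.2], these arcs would be separated from each compact subset of $U$ by crosscuts of vanishing length. But two small discs, attached at distant points of such an arc, would both come within $O(\delta)$ of the crosscut. This is impossible. So the maps converge uniformly, and the outermost loops converge to those of the CLE.

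Given these loops, their interiors carry independent $O(n)$ models, to which the same argument applies. This gives convergence up to any fixed nesting depth. A loop of diameter $\eta$ at depth $N$ requires $N$ loops of diameter at least $\eta$, which is uniformly unlikely for large $N$. ∎

*Proof of Theorem 1.2.* We use the multiplicativity argument familiar from percolation [LSW]. Let $\pi(r,R)$ be the probability that the gasket of $H_R$ meets $H_r$. This is the probability that $H_r$ is joined by pluses to the plus boundary.

Up to constant factors in $r$, the event says that the outermost loop around $0$ has conformal radius at most $r$. For CLE in $\mathbb D$, that radius is at most $\varepsilon$ with probability $\asymp\varepsilon^\alpha$ [SSW]. So Theorem 1.1 gives constants, independent of $\varepsilon$, such that
$$c\varepsilon^\alpha\le\liminf_{R\to\infty}\pi(\varepsilon R,R)\le\limsup_{R\to\infty}\pi(\varepsilon R,R)\le C\varepsilon^\alpha.\tag{3.10}$$

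For $2r\le s\le R/2$, we also have
$$c\,\pi(r,s)\,\pi(s/2,R)\le\pi(r,R)\le\pi(r,s)\,\pi(s,R).\tag{3.11}$$
The upper bound holds because plus boundary conditions are maximal. For the lower bound, consider the outermost plus circuit in $H_s\setminus H_{s/2}$. By FKG, it exists and is joined to $\partial H_R$ with probability at least $c\pi(s/2,R)$. The law inside it dominates that of $H_s$.

Iterate (3.11) over scales with ratio $\varepsilon$, and use (3.10). Every limit point of $-\log\pi(0,L)/\log L$ is then within $O(1/|\log\varepsilon|)$ of $\alpha$. Letting $\varepsilon\to0$ gives $\pi(0,L)=L^{-\alpha+o(1)}$.

Finally, by monotonicity, a site at distance $d$ from $\partial H_L$ lies in the gasket with probability between $\pi(0,2L)$ and $\pi(0,d)$. Since $\alpha<1$, summing over sites gives $L^{2-\alpha+o(1)}$. ∎

## References

[AB] M. Aizenman and A. Burchard. Hölder regularity and dimension bounds for random curves. *Duke Math. J.* 99 (1999).

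[AK] T. Alberts and M. Kozdron. Intersection probabilities for a chordal SLE path and a semicircle. *Electron. Commun. Probab.* 13 (2008).

[A1] E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu. Conformal invariance of the six-vertex model's height function. arXiv:2610.07454.

[A2] E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.

[BH] S. Benoist and C. Hongler. The scaling limit of critical Ising interfaces is CLE₃. *Ann. Probab.* 47 (2019).

[CN] F. Camia and C. Newman. Two-dimensional critical percolation: the full scaling limit. *Comm. Math. Phys.* 268 (2006).

[CDHKS] D. Chelkak, H. Duminil-Copin, C. Hongler, A. Kemppainen and S. Smirnov. Convergence of Ising interfaces to Schramm's SLE curves. *C. R. Math.* 352 (2014).

[DGPS] H. Duminil-Copin, A. Glazman, R. Peled and Y. Spinka. Macroscopic loops in the loop O(n) model at Nienhuis' critical point. *J. Eur. Math. Soc.* 23 (2021).

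[DKLM] H. Duminil-Copin, K. Kozlowski, P. Lammers and I. Manolescu. Gaussian free field convergence of the six-vertex model with −1 ≤ Δ ≤ −1/2. arXiv:2603.06268.

[DCS] H. Duminil-Copin and S. Smirnov. The connective constant of the honeycomb lattice equals √(2+√2). *Ann. of Math.* 175 (2012).

[Du] B. Duplantier. *Phys. Rev. Lett.* 64 (1990), 493.

[DS] B. Duplantier and H. Saleur. *Phys. Rev. Lett.* 63 (1989), 2536.

[F] P. Fendley. Integrability and braided tensor categories. arXiv:2008.02292.

[IWWZ] Y. Ikhlef, R. Weston, M. Wheeler and P. Zinn-Justin. Discrete holomorphicity and quantized affine algebras. arXiv:1302.4649.

[J] V. Jones. Index for subfactors. *Invent. Math.* 72 (1983).

[KN] W. Kager and B. Nienhuis. A guide to stochastic Löwner evolution and its applications. *J. Stat. Phys.* 115 (2004).

[K] L. Kauffman. State models and the Jones polynomial. *Topology* 26 (1987).

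[KS] A. Kemppainen and S. Smirnov. Random curves, scaling limits and Loewner evolutions. *Ann. Probab.* 45 (2017).

[LSW] G. Lawler, O. Schramm and W. Werner. One-arm exponent for critical 2D percolation. *Electron. J. Probab.* 7 (2002).

[MSW] J. Miller, N. Sun and D. Wilson. The Hausdorff dimension of the CLE gasket. *Ann. Probab.* 42 (2014).

[NW] Ş. Nacu and W. Werner. Random soups, carpets and fractal dimensions. *J. Lond. Math. Soc.* 83 (2011).

[NN] J. Neuwirth and D. Newman. Positive $H^{1/2}$ functions are constants. *Proc. Amer. Math. Soc.* 18 (1967).

[N] B. Nienhuis. Exact critical point and critical exponents of O(n) models in two dimensions. *Phys. Rev. Lett.* 49 (1982).

[O1] OpenAI. Conformal limits of critical square-lattice random-cluster interfaces. Preprint (2026), github.com/openai/math.

[O2] OpenAI. Gaussian free-field limits of weighted integer Lipschitz heights; and The Gaussian free field limit of integer Lipschitz heights with two-arc boundary data. Preprints (2026), github.com/openai/math.

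[P] Ch. Pommerenke. *Boundary Behaviour of Conformal Maps*. Springer (1992).

[SSW] O. Schramm, S. Sheffield and D. Wilson. Conformal radii for conformal loop ensembles. *Comm. Math. Phys.* 288 (2009).

[Sh] S. Sheffield. Exploration trees and conformal loop ensembles. *Duke Math. J.* 147 (2009).

[SW] S. Sheffield and W. Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. *Ann. of Math.* 176 (2012).

[Sm] S. Smirnov. Towards conformal invariance of 2D lattice models. *Proc. ICM* (2006); and Discrete complex analysis and probability. *Proc. ICM* (2010).

[Z] D. Zhan. SLE$_\kappa(\rho)$ bubble measures. Preprint (2022).
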